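\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\tO}{\widetilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Every Approximation Algorithm over a Polynomial-Size Universe\\ Can Be Made Differentially Private}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a black-box transformation that makes any approximation algorithm differentially private and keeps its approximation ratio. Consider a problem with at most $e^d$ solutions, whose objective is a sum of $[0,1]$-valued terms, one for each of $m$ records from a universe of size $N$. From any polynomial-time $\alpha$-approximation we obtain a pure $\eps$-differentially private algorithm, running in time polynomial in $N$, with expected value at least
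\[
\alpha\,\OPT-\eta m\qquad\text{whenever}\qquad m\ge \mathrm{poly}(d,\log N,1/\eta)/\eps .
\]
The same holds for minimization. No convexity, stability or exactness is required of the algorithm.

This follows from a statement about arbitrary algorithms. If an algorithm performs well on $s$ random records, then from $\tO(s^3/\eps)$ records one can efficiently and privately construct $s$ synthetic records on which it performs almost as well. Under $(\eps,\delta)$-privacy, $\tO(s^{5/2}/\eps)$ records suffice. The construction is a private method of conditional expectations, in which the data itself supplies the random completions. For algorithms that round an LP or SDP relaxation, a second construction needs only $\tO(d^{3/2}/\eps)$ records, however complex the relaxation is.

We apply these results to constraint satisfaction, learning and hypergraph partitioning.
\end{abstract}

\section{Introduction}

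A randomized algorithm $\mathcal M$ is $(\eps,\delta)$-differentially private (DP)~\cite{DMNS06} if
\[
\Pr[\mathcal M(x)\in E]\le e^\eps\Pr[\mathcal M(x')\in E]+\delta
\]
for all events $E$ and all datasets $x,x'$ that differ in one record. The case $\delta=0$ is called pure DP.

Many optimization problems on sensitive data have the following form. There is a public universe $\X$ of $N$ possible records and a public set $\F$ of solutions. A dataset $x\in\X^m$ gives each solution $y$ the value
\begin{equation}\label{eq:problem}
\val_x(y)=\sum_{i=1}^m f(x_i,y),\qquad f:\X\times\F\to[0,1].
\end{equation}
Records may be edges, constraints, clients or labeled examples. We write $d=\max\{1,\log|\F|\}$. In these problems $N$ is typically polynomial in the description size and $|\F|$ is exponential.

If running time is ignored, privacy is cheap: the exponential mechanism~\cite{MT07} loses only $O(d/\eps)$ in value. However, it samples from a Gibbs distribution on $\F$, which is intractable in general. Since the work of Gupta, Ligett, McSherry, Roth and Talwar~\cite{GLMRT10}, efficient private approximation algorithms have therefore been designed one problem at a time.

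Synthetic data lets one handle a family of problems at once. Eli\'a\v{s} et al.~\cite{EKK+26} recently gave a polynomial-time private release of a graph that preserves all cuts up to a factor $1\pm\gamma$ and additive error $\tO(n)$; see also~\cite{LM26}. Running a nonprivate algorithm on the released graph then transfers its ratio to the private setting, for Max-Cut, bisection and other cut problems. Their release depends on a semidefinite program specific to cuts. This leaves open whether the transfer reflects something about cuts or something about privacy:
\begin{quote}
\emph{Is every approximation ratio that is achievable in polynomial time also achievable privately in polynomial time?}
\end{quote}

Adding noise to all $N$ counts gives a trivial answer when $m\gg N$. The question concerns datasets of size $\mathrm{poly}(d,\log N)$, which can be far smaller than $N$. In this regime the usual generic tools do not apply. An approximation algorithm may return unrelated solutions on similar inputs, so its outputs cannot be aggregated. It may also use its slack to encode input records in the solution it returns.

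We answer the question positively for every problem of the form \eqref{eq:problem}, up to additive error $\eta m$ for any $\eta>0$.

\subsection{Our Results}

Throughout, $0<\eps\le1$, $0\le\delta\le1/2$ and $0<\eta,\beta<1$. The notation $\tO$ hides factors polylogarithmic in $N$ and in the other parameters, including $1/\delta$ when $\delta>0$.

Our main theorem concerns an arbitrary randomized algorithm $\A$ that takes $s$ records. A utility $u(x,y)\in[0,1]$ measures how good an output $y$ is for the dataset $x$. The benchmark is the nonprivate performance
\[
\mathrm{NP}(x)=\E\,u(x,\A(S)),
\]
where $S$ consists of $s$ records drawn independently and uniformly from $x$.

\begin{theorem}\label{thm:main}
Suppose that changing one record of $x\in\X^m$ changes $u(x,y)$ by at most $s/m$ for every $y$. Let $\ell=\log(3sN/\beta)$ and assume
\[
m\ge\frac{20\,s^3\ell}{\eta\eps}\quad\text{if }\delta=0,
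\qquad
m\ge\frac{57\,s^{5/2}\ell\sqrt{\log(1/\delta)}}{\eta\eps}\quad\text{if }\delta>0.
\]
There is an $(\eps,\delta)$-DP algorithm that outputs $Z\in\X^s$ such that, with probability at least $1-\beta$,
\[
\E_{\A}\,u(x,\A(Z))\ge \mathrm{NP}(x)-\eta .
\]
Its running time and its number of calls to $\A$ and $u$ are $\tO(N)\cdot\mathrm{poly}(s,1/\eta,1/\eps)$.
\end{theorem}

Privacy holds for every $\A$. Thus $\A$ may be a heuristic with no proven guarantee, and the private algorithm still matches its performance on the dataset at hand. For approximation algorithms we obtain the following.

\begin{theorem}\label{thm:approx}
Let $\A$ be an $\alpha$-approximation algorithm, in expectation, for maximizing \eqref{eq:problem}. There is an $(\eps,\delta)$-DP algorithm whose output $y\in\F$ satisfies
\[
\E\,\val_x(y)\ge\alpha\,\OPT(x)-\eta m,
\]
provided that $m\ge\tO(d^3/(\eta^7\eps))$ if $\delta=0$, or $m\ge\tO(d^{5/2}/(\eta^6\eps))$ if $\delta>0$. It runs in time $\mathrm{poly}(N,m)$, given oracles for $\A$ and $f$. For minimization, a $\rho$-approximation yields $\E\,\val_x(y)\le\rho\,\OPT(x)+\eta m$ under the same conditions.
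\end{theorem}

Many of the best known ratios come from rounding a relaxation, and here we can use fewer records. Identify a multiset of records with its histogram $c\in\mathbb N^\X$. A \emph{relaxation} is a compact set $K\subseteq[0,1]^\X$ for which we can compute $\LP(c)=\max_{z\in K}\ip cz$. An \emph{$\alpha$-rounding algorithm}, where $\alpha\le1$, returns for every $c$ a solution $y$ with $\val_c(y)\ge\alpha\,\LP(c)$. Usually $K$ contains all the vectors $f(\cdot,y)$, so that $\LP\ge\OPT$.

\begin{theorem}\label{thm:round}
Given a relaxation and an $\alpha$-rounding algorithm, there is an $(\eps,\delta)$-DP algorithm, running in oracle time $\mathrm{poly}(N,m)$, whose output satisfies
\[
\val_x(y)\ge\alpha\,\LP(x)-\eta m
\]
with probability at least $1-\beta$. It requires $m\ge\tO(d^2/(\eta^8\eps))$ if $\delta=0$, and $m\ge\tO(d^{3/2}/(\eta^6\eps))$ if $\delta>0$. For minimization with rounding ratio $\rho\geq1$, the guarantee is $\val_x(y)\le\rho\,(\LP(x)+\eta m)$.
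\end{theorem}

The bound involves only the number of integral solutions. The relaxation may have dimension $N$, and it may overfit any sample of this size. Theorem~\ref{thm:round} is a privacy analogue of the theorem of Lavi and Swamy~\cite{LS11}, which turns rounding algorithms for packing problems into truthful mechanisms.

\begin{table}[t]
\centering\small
\caption{Number of records that suffices for additive error $\eta m$, for constant $\eta$ and $\eps$. Here ``polynomial'' allows time polynomial in $N$.}
\label{tab}
\begin{tabular}{@{}llllll@{}}
\toprule
Method & Applies to & Ratio & Time & Pure DP & Approx.\ DP\\
\midrule
\cite{MT07} & any problem & $1$ & $e^{d}$ & $O(d)$ & $O(d)$\\
Noisy histogram & any algorithm & kept & polynomial & $O(N)$ & $O(N)$\\
\cite{EKK+26} & graph cut problems & kept & polynomial & --- & $\tO(n)$\\
Theorem~\ref{thm:approx} & any algorithm & kept & polynomial & $\tO(d^3)$ & $\tO(d^{5/2})$\\
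Theorem~\ref{thm:round} & any rounding algorithm & kept & polynomial & $\tO(d^2)$ & $\tO(d^{3/2})$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Applications.}
Appendix~\ref{app:app} gives three applications.
\begin{itemize}
\item For every maximization problem with $\OPT=\Omega(m)$, including every Max-CSP of fixed arity over a fixed alphabet, the guarantee becomes $(\alpha-\gamma)\OPT-\tO(d^3/\eps)$ under pure DP.
\item Every efficient learner over a polynomial-size domain becomes an efficient pure-DP learner with the same output class. Its sample size depends only polylogarithmically on the domain size.
\item For hypergraph partitioning at any constant rank, every $\rho$-approximation becomes a private algorithm with cost $(1+\gamma)\rho\,\OPT+\tO(\rho n^4/\eps)$. This error has no $\eta m$ term, and its exponent does not depend on the rank.
\end{itemize}

\paragraph{Limitations.}
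Our bounds are polynomial in $d$, whereas that of the exponential mechanism is linear (Table~\ref{tab}). For cuts in graphs, the bound of~\cite{EKK+26} is much stronger than ours. We do not know whether $\tO(s/\eps)$ records suffice in Theorem~\ref{thm:main}. The dependence of the running time on $N$ cannot be removed: Appendix~\ref{app:lb} shows that $\Omega(N/m)$ oracle calls are necessary. For exponentially large universes there are also cryptographic obstacles~\cite{UV11,BZ16}.

\subsection{Technical Overview}

\subsubsection{The Algorithm}

We never publish an output that $\A$ produces on real records. Instead, we publish an \emph{input} for $\A$. The exponential mechanism over $\X^s$ would find a good input, but there are $N^s$ candidates. Selecting one record at a time would be efficient if we could tell which prefixes have good completions.

The private data tells us this. Define the value of a prefix as the expected utility obtained by completing it with random \emph{real} records and running $\A$. This value has three properties.
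\begin{itemize}
\item It can be estimated by simulation.
\item It has sensitivity $O(s/m)$, since a given record rarely appears in the completion.
\item Some next record does not decrease it, since appending a random real record preserves it on average.
\end{itemize}
We therefore choose each record by the exponential mechanism over $\X$. The empty prefix has value $\mathrm{NP}(x)$. After $s$ steps no real records remain in the input, and little value has been lost.

\subsubsection{The Analysis: Main Challenges}

\paragraph{Using the guarantee of $\A$ only once.}
A natural alternative is to run $\A$ on real data, privately imitate the resulting solutions, and run $\A$ again on the imitation. This invokes the approximation guarantee twice and squares the ratio. We invoke it only at the empty prefix. From then on we track the actual performance of $\A$, so the synthetic records need not resemble the data in any other respect.

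\paragraph{Pure privacy from simulation.}
Simulated scores have low sensitivity only with high probability. Each step has just $N$ outcomes, however. Mixing in a little of the uniform distribution therefore turns the additive error in the outcome probabilities into a multiplicative one.

\paragraph{Relaxations that overfit.}
The value $\LP$ changes by at most one per record, and exploiting this saves a factor of $d$. Its optimizer may simply memorize the dataset, so we never use the optimizer. We score each possible record by the \emph{marginal} increase in $\LP$ when that record is added with a large weight. These scores are stable and are large on the data. Along a batch of sampled records they telescope to a lower bound on the $\LP$ value of the batch. This is enough to run multiplicative weights against the rounding algorithm.

\subsubsection{Comparison to Prior Work}

Subsample-and-aggregate~\cite{NRS07} and recent black-box wrappers~\cite{BLMS26,AAS26} privatize real-valued or vector-valued estimators. The transformations in~\cite{Tet22,BGMZ23} privatize algorithms that approximate a number. Our outputs are solutions in an unstructured set.

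Neel, Roth and Wu~\cite{NRW19} use an exact optimization oracle for classes with small separator sets. They also emphasize that privacy should survive the failure of the oracle, as it does here. Their algorithms avoid time polynomial in $N$, while ours need neither exactness nor separator sets. The sketch-and-decode framework~\cite{CSS26} reaches optimal privacy cost for several problems, using a convex relaxation whose solutions can be decoded from a low-dimensional sketch. Private approximation ratios for Max-CSP are studied in~\cite{DLM+26}.

Several ingredients have precedents. Exponential-time selection of a short description or a small database goes back to~\cite{KLNRS11,BLR13}. Afzali et al.~\cite{AAB+26} run a nonprivate distribution learner on a privately generated sample. Private optimization one coordinate at a time appears in~\cite{BMNS19,KT26}, for structured objectives. The method of conditional expectations is due to Erd\H{o}s and Selfridge~\cite{ES73}, and its implementation by random completions is used in~\cite{EMM20}. To our knowledge, it is new to draw the completions from the private data so as to privatize an arbitrary algorithm. Our second algorithm is related to metarounding~\cite{CV02} and private multiplicative weights~\cite{HR10}.

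\paragraph{Organization.}
Section~\ref{sec:prelim} collects standard tools and Section~\ref{sec:alg} describes both algorithms. Section~\ref{sec:priv} proves privacy. Section~\ref{sec:util} proves utility and the three theorems. The appendices contain the applications and the lower bound.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural and $N\ge2$. The size $m$ is public, and neighboring datasets differ by the replacement of one record. As in~\cite{EKK+26}, we work in the real RAM model. For $k\ge1$, define the per-step budget
\[
\eps_0(k,\eps,\delta)=
\begin{cases}\eps/k,&\delta=0,\\[2pt] \eps\big/\bigl(2\sqrt{2k\log(1/\delta)}\bigr),&0<\delta\le1/2.\end{cases}
\]
It is always at most $1$. The next lemma is basic or advanced composition with these parameters.

\begin{lemma}[Composition~\cite{DR14}]\label{lem:comp}
An adaptive composition of $k$ mechanisms, each $\eps_0(k,\eps,\delta)$-DP given the preceding outputs, is $(\eps,\delta)$-DP.
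\end{lemma}

\begin{lemma}[Exponential mechanism~\cite{MT07}]\label{lem:em}
For a score $v$ on a set of size $N$, let $\sigma_v(a)\propto e^{\lambda v(a)}$. If $\|v-v'\|_\infty\le\Delta$, then $\sigma_v(a)\le e^{2\lambda\Delta}\sigma_{v'}(a)$ for all $a$. A sample $a\sim\sigma_v$ satisfies $v(a)\ge\max v-\lambda^{-1}\log(N/\nu)$ with probability at least $1-\nu$.
\end{lemma}

\begin{lemma}[Multiplicative weights~\cite{AHK12}]\label{lem:mw}
Let $0<\theta\le1$ and $g_1,\dots,g_J\in[-1,1]^\X$. Let $p_1$ be uniform and $p_{j+1}(a)\propto p_j(a)e^{\theta g_j(a)}$. For every distribution $\mu$ on $\X$,
\[
\sum_{j=1}^J\ip\mu{g_j}\le\sum_{j=1}^J\ip{p_j}{g_j}+\frac{\log N}\theta+\theta J .
\]
\end{lemma}

\section{The Algorithm}\label{sec:alg}

\subsection{Sampling programs}

We use a model that also covers nonuniform and adaptive sampling.

\begin{definition}
A \emph{sampling program} of length $s$ over an alphabet $\Sigma$ specifies two things for each dataset $x$. The first is a distribution $P_x(\cdot\mid h)$ on $\Sigma$ for every string $h$ of length less than $s$. The second is a random payoff in $[0,1]$ for every string of length $s$.

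A \emph{simulation from $h$} extends $h$ to length $s$ according to $P_x$ and returns the payoff. Let $V_x(h)$ be its expectation. The program is \emph{$\Delta$-stable} if $|V_x(h)-V_{x'}(h)|\le\Delta$ for all $h$ and all neighbors $x,x'$.
\end{definition}

\begin{lemma}\label{lem:stable}
Suppose that for all neighbors $x,x'$, the distributions $P_x(\cdot\mid h)$ and $P_{x'}(\cdot\mid h)$ are within total variation distance $\tau$ for every $h$. Suppose also that the expected payoffs of each complete string differ by at most $\kappa$. Then the program is $(s\tau+\kappa)$-stable.
\end{lemma}

\begin{proof}
Couple the two simulations step by step. They produce different strings with probability at most $s\tau$. On equal strings the expected payoffs differ by at most $\kappa$.
\end{proof}

\subsection{SelectSample: private conditional expectations}

\paragraph{Algorithm 1 (SelectSample).}
The input is a dataset $x$ and a $\Delta$-stable program with $|\Sigma|=N$. Set
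\[
\eps_0=\eps_0(s,\eps,\delta),\quad
\lambda=\frac{\eps_0}{8\Delta},\quad
\nu=\frac\beta{3s},\quad
\xi=\frac{\eps_0\nu}{16N},\quad
R=\left\lceil\frac{\log(2N/\xi)}{2\Delta^2}\right\rceil .
\]
Start with the empty string $h$ and repeat the following $s$ times.
\begin{enumerate}
\item For each $a\in\Sigma$, let $\widehat v(a)$ be the average of $R$ fresh simulations from $ha$.
\item With probability $\nu$ choose $a$ uniformly. Otherwise choose $a$ with probability proportional to $e^{\lambda\widehat v(a)}$.
\item Publish $a$ and set $h\gets ha$.
\end{enumerate}
Return $Z=h$. The simulations are never published.

Call a step \emph{accurate} if $|\widehat v(a)-V_x(ha)|\le\Delta$ for all $a$. By Hoeffding's inequality and a union bound, each step is accurate with probability at least $1-\xi$, for every $x$ and $h$.

\subsection{BoostRounding: boosting with marginal values}

\paragraph{Algorithm 2 (BoostRounding).}
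Let $w\in\mathbb N^\X$ be the histogram of $x$, and let $\mathbf 1_a$ be the histogram of the single record $a$. Set
\[
\theta=\frac\eta6,\quad
J=\left\lceil\frac{\log N}{\theta^2}\right\rceil,\quad
k=\left\lceil\frac{\log(4J|\F|/\beta)}{\theta^2}\right\rceil,\quad
\eps_1=\eps_0(kJ,\eps/2,\delta),\quad
L=\left\lceil\frac{4\theta J}{\eps_1}\right\rceil .
\]
Let $p_1$ be uniform on $\X$. For $j=1,\dots,J$, do the following.
\begin{enumerate}
\item Draw and publish independent records $a_1,\dots,a_k\sim p_j$. Let $c_t=\sum_{i\le t}\mathbf 1_{a_i}$, with $c_0=0$.
\item Let $y_j$ be the output of the rounding algorithm on $c_k$.
\item For each $a\in\X$ compute
\[
z_{j,t}(a)=\frac{\LP(w+Lc_{t-1}+L\mathbf 1_a)-\LP(w+Lc_{t-1})}{L},
\qquad z_j=\frac1k\sum_{t=1}^k z_{j,t}.
\]
\item Put $g_j=\alpha z_j-f(\cdot,y_j)$ and $p_{j+1}(a)\propto p_j(a)e^{\theta g_j(a)}$.
\end{enumerate}
Return $y_j$ with probability proportional to $\exp(\eps\,\val_x(y_j)/4)$.

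Since $K\subseteq[0,1]^\X$, we have $z_{j,t}\in[0,1]^\X$ and $g_j\in[-1,1]^\X$. The vectors $z_j$ and $p_j$ are never published.

\section{Privacy Analysis}\label{sec:priv}

\begin{lemma}\label{lem:priv1}
SelectSample is $(\eps,\delta)$-DP.
\end{lemma}

\begin{proof}
Fix a prefix $h$ and put $b=\lambda\Delta=\eps_0/8$. Let $Q_x$ be the distribution of the next symbol, averaged over the simulations. We compare it with the distribution that uses exact scores,
\[
\pi_x(a)=\frac\nu N+(1-\nu)\frac{e^{\lambda V_x(ha)}}{\sum_{a'}e^{\lambda V_x(ha')}} .
\]
Fix any accurate outcome of the simulations. By Lemma~\ref{lem:em}, the conditional probability of choosing $a$ is within a factor $e^{\pm2b}$ of $\pi_x(a)$. Moreover, $\xi=b\nu/(2N)\le(b/2)\pi_x(a)$. Hence
\begin{align*}
Q_x(a)&\le e^{2b}\pi_x(a)+\xi\le(e^{2b}+b/2)\pi_x(a)\le e^{3b}\pi_x(a),\\
Q_x(a)&\ge(1-\xi)e^{-2b}\pi_x(a)\ge(1-b/2)e^{-2b}\pi_x(a)\ge e^{-3b}\pi_x(a).
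\end{align*}
For neighbors $x,x'$, stability and Lemma~\ref{lem:em} give $\pi_x(a)\le e^{2b}\pi_{x'}(a)$. Therefore $Q_x(a)\le e^{8b}Q_{x'}(a)=e^{\eps_0}Q_{x'}(a)$. Each step is thus $\eps_0$-DP, and Lemma~\ref{lem:comp} applies.
\end{proof}

\begin{lemma}\label{lem:priv2}
BoostRounding is $(\eps,\delta)$-DP.
\end{lemma}

\begin{proof}
Fix the records published before round $j$. This fixes the earlier histograms and the solutions $y_1,\dots,y_{j-1}$. Replacing one record of $x$ changes each value $\LP(w+c)$ by at most $1$, so it changes each $z_i(a)$ by at most $2/L$. The exponent $\theta\sum_{i<j}g_i(a)$ that defines $p_j$ then changes by at most $2\theta J/L\le\eps_1/2$.

By Lemma~\ref{lem:em}, each draw from $p_j$ is $\eps_1$-DP. By Lemma~\ref{lem:comp}, all $kJ$ draws together are $(\eps/2,\delta)$-DP. The final selection uses a score of sensitivity $1$ and is $(\eps/2)$-DP.
\end{proof}

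\section{Utility Analysis}\label{sec:util}

\subsection{Arbitrary algorithms}

\begin{lemma}\label{lem:util1}
Let $\ell=\log(3sN/\beta)$. With probability at least $1-\beta$, the output of SelectSample satisfies
\[
V_x(Z)\ge V_x(\varnothing)-\frac{10\,s\Delta\ell}{\eps_0}.
\]
\end{lemma}

\begin{proof}
For every incomplete prefix $h$,
\[
V_x(h)=\sum_aP_x(a\mid h)V_x(ha)\le\max_aV_x(ha).
\]
Consider three events in a step: the step is accurate, the uniform choice is not used, and the chosen symbol satisfies $\widehat v(a)\ge\max\widehat v-\ell/\lambda$. Since $\ell=\log(N/\nu)$, all three hold except with probability $\xi+2\nu\le\beta/s$. In that case
\[
V_x(ha)\ge\max_{a'}V_x(ha')-2\Delta-\frac{8\Delta\ell}{\eps_0}\ge V_x(h)-\frac{10\Delta\ell}{\eps_0},
\]
where we used $\ell\ge1\ge\eps_0$. Sum over the $s$ steps and take a union bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
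Let $\Sigma=\X$. Let every step of the program draw a uniformly random record of $x$, and let the payoff of $Z$ be $u(x,\A(Z))$. Then $V_x(\varnothing)=\mathrm{NP}(x)$ and $V_x(Z)=\E_\A u(x,\A(Z))$.

By Lemma~\ref{lem:stable} with $\tau=1/m$ and $\kappa=s/m$, the program is $(2s/m)$-stable. Put $\Delta=\eta\eps_0/(10s\ell)$. The assumption on $m$ implies $m\ge20s^2\ell/(\eta\eps_0)$, that is, $2s/m\le\Delta$. Run SelectSample with this $\Delta$. Lemma~\ref{lem:priv1} gives privacy and Lemma~\ref{lem:util1} gives utility. The algorithm performs $sNR$ simulations, each with one call to $\A$ and one to $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $s=\lceil5d/\eta^2\rceil$ and $u(x,y)=\val_x(y)/m$, which has sensitivity $1/m$. Let $S$ be a sample of $s$ records from $x$. Hoeffding's lemma and the maximal inequality for subgaussian variables give
\[
\E\max_{y\in\F}\left(\frac{\val_S(y)}s-\frac{\val_x(y)}m\right)\le\sqrt{\frac d{2s}}\le\frac\eta3 .
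\]
Evaluating an optimal solution for $x$ on $S$ shows that $\E\,\OPT(S)/s\ge\OPT(x)/m$. Hence
\[
\mathrm{NP}(x)\ge\frac{\E\,\val_S(\A(S))}s-\frac\eta3\ge\frac{\alpha\,\OPT(x)}m-\frac\eta3 .
\]
Apply Theorem~\ref{thm:main} with accuracy $\eta/3$ and failure probability $\eta/3$, and output $\A(Z)$. The output is private by postprocessing, and its expected utility is at least $\mathrm{NP}(x)-2\eta/3$. Substituting $s$ gives the bounds on $m$.

For minimization take $u=1-\val_x/m$. The deviation bound holds with the opposite sign, and $\E\,\OPT(S)/s\le\OPT(x)/m$. Thus $\mathrm{NP}(x)\ge1-\rho\,\OPT(x)/m-\eta/3$, and the rest of the proof is the same.
\end{proof}

\subsection{Rounding algorithms}

The first lemma shows that the marginal scores are large on the data. The second shows that the rounded solution matches them on the current distribution.

\begin{lemma}\label{lem:data}
In every round of BoostRounding, $\ip w{z_j}\ge\LP(w)-kL$.
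\end{lemma}

\begin{proof}
Fix $t$, and let $z^*\in K$ attain $\LP(w+Lc_{t-1})$. Evaluating $z^*$ on $w+Lc_{t-1}+L\mathbf 1_a$ shows that $z_{j,t}(a)\ge z^*(a)$ for all $a$. Therefore
\[
\ip w{z_{j,t}}\ge\ip w{z^*}=\LP(w+Lc_{t-1})-L\ip{c_{t-1}}{z^*}\ge\LP(w)-kL .
\]
Average over $t$.
\end{proof}

\begin{lemma}\label{lem:batch}
With probability at least $1-\beta/2$, we have $\ip{p_j}{g_j}\le2\theta$ in every round.
\end{lemma}

\begin{proof}
Condition on the history before round $j$. The marginal values telescope, and $\LP$ is subadditive and homogeneous. Hence
\begin{equation}\label{eq:tele}
\sum_{t=1}^kz_{j,t}(a_t)=\frac{\LP(w+Lc_k)-\LP(w)}L\le\LP(c_k).
\end{equation}
The vector $z_{j,t}$ is determined by $a_1,\dots,a_{t-1}$, and $a_t$ is a fresh draw from $p_j$. By the Azuma--Hoeffding inequality, the left side of \eqref{eq:tele} is at least $k(\ip{p_j}{z_j}-\theta)$, except with probability $e^{-2k\theta^2}$.

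By Hoeffding's inequality, $\ip{p_j}{f(\cdot,y)}\ge\val_{c_k}(y)/k-\theta$ for all $y\in\F$, except with probability $|\F|e^{-2k\theta^2}$. When both bounds hold,
\[
\ip{p_j}{f(\cdot,y_j)}\ge\frac{\alpha\,\LP(c_k)}k-\theta\ge\alpha\ip{p_j}{z_j}-2\theta .
\]
By the choice of $k$, the failure probabilities over the $J$ rounds sum to at most $\beta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Privacy is Lemma~\ref{lem:priv2}. Assume that $m\ge kL/\theta$. Since $kL/\theta=O(kJ/\eps_1)$ and $kJ=\tO(d/\eta^4)$, this is the stated condition on $m$.

Apply Lemma~\ref{lem:mw} with $\mu=w/m$. On the event of Lemma~\ref{lem:batch}, it gives $J^{-1}\sum_j\ip\mu{g_j}\le4\theta$. Together with Lemma~\ref{lem:data}, this yields
\[
\frac1J\sum_{j=1}^J\val_x(y_j)\ge\alpha\bigl(\LP(w)-kL\bigr)-4\theta m\ge\alpha\,\LP(w)-5\theta m .
\]
By Lemma~\ref{lem:em}, the final selection loses at most $(4/\eps)\log(2J/\beta)\le kL\le\theta m$, except with probability $\beta/2$. The total loss is at most $6\theta m=\eta m$. The algorithm makes $O(NkJ)$ oracle calls.

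For minimization, $\LP$ is a minimum over $K$, and we use $g_j=f(\cdot,y_j)/\rho-z_j$. The final selection uses the score $-\val_x$. Privacy is unchanged. With $z^*$ now a minimizer, we have $z_{j,t}\le z^*$, so
\[
\ip w{z_{j,t}}\le\LP(w+Lc_{t-1})\le\LP(w)+kL .
\]
Superadditivity reverses the inequality in \eqref{eq:tele}. The opposite tail bounds then give $\ip{p_j}{g_j}\le2\theta$ as before. Lemma~\ref{lem:mw} shows that the average of $\val_x(y_j)$ is at most $\rho(\LP(w)+5\theta m)$, and the final selection loses at most $\theta m$.
\end{proof}

\appendix
\section{Applications}\label{app:app}

\subsection{Maximization problems with a large optimum}

\begin{corollary}\label{cor:csp}
Suppose that $\OPT(x)\ge cm$ on all instances, for a constant $c>0$, and fix $\gamma\in(0,1)$. Every polynomial-time $\alpha$-approximation yields an $\eps$-DP algorithm, running in time $\mathrm{poly}(N,m)$, with expected value at least $(\alpha-\gamma)\OPT-\tO(d^3/\eps)$.
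\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:approx} with $\eta=c\gamma$. If $m$ is below the required threshold, then so is $\OPT$, and any fixed solution meets the guarantee.
\end{proof}

Consider a Max-CSP on $n$ variables, with fixed arity and alphabet and with individually satisfiable constraints. Then $d=O(n)$ and $N=n^{O(1)}$, and a random assignment shows that $\OPT=\Omega(m)$. For rounding algorithms, Theorem~\ref{thm:round} improves the additive error to $\tO(n^{3/2}/\eps)$ under approximate DP.

The proof of Theorem~\ref{thm:approx} uses the guarantee of $\A$ only on samples of $x$. It therefore also covers algorithms that work only on satisfiable instances, such as Gaussian elimination. On other inputs we stop $\A$ at its time bound and return a default solution.

\subsection{Learning}

\begin{corollary}
Let $\A$ be a learner that takes $s$ examples from a universe of $N$ labeled examples. There is an $\eps$-DP learner that takes $\tO(s^3/(\eta\eps)+s/\eta^2)$ examples and outputs a hypothesis produced by $\A$. On every distribution, its expected error exceeds that of $\A$ by at most $5\eta$. It runs in time polynomial in $N$, the sample size, and the times needed to run $\A$ and evaluate its hypotheses.
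\end{corollary}

\begin{proof}
Draw the coins of $\A$ publicly and fix them. Apply Theorem~\ref{thm:main} with $\beta=\eta$ and with $u$ equal to the accuracy on $x$. This costs $2\eta$ in expectation.

With its coins fixed, $\A$ has at most $N^s$ possible outputs. The expected maximum gap between their empirical and true errors is at most $\eta$ once $m\ge s\log(2N)/\eta^2$. We use this bound twice, for the benchmark and for the output. Finally, $s$ records resampled from $x$ are independent draws from the distribution unless two indices coincide. This happens with probability at most $s^2/m\le\eta$.
\end{proof}

\subsection{Hypergraph partitioning}

Nonuniform sampling can remove the $\eta m$ term. Let the records be hyperedges with between $2$ and $r$ vertices from a public set of $n$ vertices. Let $\cut_x(S)$ count the records that have vertices both inside and outside $S$. The goal is to minimize $\cut_x(S)$ over a public family $\F$, such as the bisections.

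\begin{corollary}
Fix $r\ge2$ and $\gamma\in(0,1/4]$, and let $0<\delta,\beta<1/10$. Let $\A$ be a deterministic polynomial-time $\rho$-approximation for this problem on weighted hypergraphs. There is a polynomial-time $(\eps,\delta)$-DP algorithm that, with probability at least $1-\beta$, outputs $S\in\F$ with
\[
\cut_x(S)\le(1+\gamma)\rho\,\OPT+\tO(\rho n^4/\eps).
\]
\end{corollary}

\begin{proof}
\emph{Public sampling weights.}
Replace every possible hyperedge by a fixed spanning star. The dataset then becomes a weighted graph $G$ with $w_G(S)\le r\cdot\cut_x(S)$, where $w_G(S)$ is the weight of the cut $S$. Neighboring datasets give weight vectors at $\ell_1$-distance at most $2r$.

We use \cite[Theorem~1]{EKK+26} with relative error $1/4$. It gives a polynomial-time $(\eps,\delta)$-DP algorithm, for weight vectors at $\ell_1$-distance at most $1$, that outputs a nonnegative weighted graph. With probability $1-\beta$, every cut of this graph is accurate up to a factor $1\pm1/4$ and additive error $O(n\eps^{-1}\log^7(n/(\delta\beta\eps)))$. Apply it to $G/(2r)$ with parameters $(\eps/2,\delta/2,\beta/2)$ and rescale. We obtain a public graph $\widetilde G$ such that, with probability at least $1-\beta/2$,
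\begin{equation}\label{eq:cuts}
|w_{\widetilde G}(S)-w_G(S)|\le w_G(S)/4+B\quad\text{for all }S,\qquad B=\tO(n/\eps).
\end{equation}

Let $\lambda_{uv}$ and $\widetilde\lambda_{uv}$ be the minimum $u$--$v$ cut values in $G$ and $\widetilde G$. For a parameter $\Lambda\ge\max\{1,B\}$ chosen below, define
\[
\phi(e)=\max_{uv\in\mathrm{star}(e)}\min\{1/\Lambda,\;2r/\widetilde\lambda_{uv}\},\qquad W=4rn .
\]
If \eqref{eq:cuts} holds, these weights have two properties.
\begin{enumerate}
\item If $S$ cuts $e$, then $1/\phi(e)\le\cut_x(S)+\Lambda$. Indeed, $S$ separates some star edge $uv$ of $e$, and $\widetilde\lambda_{uv}\le w_{\widetilde G}(S)\le2r(\cut_x(S)+\Lambda)$.
\item $\sum_i\phi(x_i)\le W$. If $\lambda_{uv}\ge4\Lambda$, then $\widetilde\lambda_{uv}\ge\lambda_{uv}/2$. Otherwise $1/\Lambda\le4/\lambda_{uv}$. In both cases the term of $uv$ is at most $4r/\lambda_{uv}$. Now use $\sum_{uv\in E(G)}w_{uv}/\lambda_{uv}\le n-1$, which follows from Foster's theorem because the effective resistance between $u$ and $v$ is at least $1/\lambda_{uv}$.
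\end{enumerate}

\emph{The program.}
Put $D=1+\log(1+m)$ and $s=\lceil3W(n+1+\log(D/\gamma))/\gamma^2\rceil$. Each step draws the record $x_i$ with probability $\phi(x_i)/\max\{W,\sum_j\phi(x_j)\}$, and draws a null symbol with the remaining probability. A string $Z$ defines a hypergraph in which each occurrence of $e$ has weight $W/(s\phi(e))$. Its payoff is
\[
1-D^{-1}\log\bigl(1+\cut_x(\A(Z))/\Lambda\bigr)\in[0,1].
\]

We check stability for every $\widetilde G$, whether or not \eqref{eq:cuts} holds. The unnormalized sampling weights, including that of the null symbol, sum to at least $W$. Between neighbors they change by at most $3/\Lambda$ in $\ell_1$ norm. So the sampling distribution changes by at most $3/(\Lambda W)$ in total variation. The payoff changes by at most $1/\Lambda$. By Lemma~\ref{lem:stable}, the program is $\Delta$-stable for
\[
\Delta=\frac{3s}{\Lambda W}+\frac1\Lambda=\tO(n/\Lambda).
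\]
Run SelectSample with parameters $(\eps/2,\delta/2,\beta/2)$ and output $\A(Z)$. The whole algorithm is $(\eps,\delta)$-DP by composition. Since $s=\tO(n^2)$ and $1/\eps_0=\tO(n/\eps)$, we can choose $\Lambda=\tO(n^4/\eps)$ so that the loss in Lemma~\ref{lem:util1} is at most $\gamma/D$.

\emph{The initial value.}
Assume \eqref{eq:cuts}. In a simulation from the empty string, the sampled weight of a cut $S$ has mean $\cut_x(S)$, by property~2. By property~1 it is a sum of $s$ independent terms, each at most $W(\cut_x(S)+\Lambda)/s$. By the Chernoff bound, it deviates from its mean by more than $\gamma(\cut_x(S)+\Lambda)$ with probability at most $2e^{-\gamma^2s/(3W)}$. The probability that this happens for some $S$ is at most $\gamma/D$. Otherwise the output $S$ of $\A$ satisfies
\[
1+\frac{\cut_x(S)}\Lambda\le M:=\rho\,\frac{1+\gamma}{1-\gamma}\left(1+\frac{\OPT}\Lambda\right).
\]
Hence $V_x(\varnothing)\ge1-(\log M+\gamma)/D$. Lemma~\ref{lem:util1} now gives $1+\cut_x(\A(Z))/\Lambda\le e^{2\gamma}M$, except with probability $\beta/2$. Rescaling $\gamma$ by a constant completes the proof.
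\end{proof}

\section{Lower Bound on the Number of Oracle Calls}\label{app:lb}

\begin{proposition}
Let $\eps\le1$ and $\delta\le1/(4m)$. Suppose a mechanism is $(\eps,\delta)$-DP for all oracles $\A,u$, and meets the guarantee of Theorem~\ref{thm:main} with $s=1$ and $\eta=\beta=1/2$. Then it must make at least $N/(4em)-1$ calls to $u$ in the worst case.
\end{proposition}

\begin{proof}
Let $\A$ be the identity. Draw $x_1,\dots,x_m$ independently and uniformly from $\X$, and let $T=\{x_1,\dots,x_m\}$. Let the oracle $u$ ignore its dataset argument and return $\mathbf 1[y\in T]$. Then $\mathrm{NP}(x)=1$, so the mechanism $\mathcal M^T$ must output an element of $T$ with probability at least $1/2$.

Let $x^{(i)}$ be $x$ with $x_i$ replaced by a fixed record. With the oracle held fixed, privacy gives
\[
\Pr[\mathcal M^T(x)=x_i]\le e\,\Pr[\mathcal M^T(x^{(i)})=x_i]+\delta .
\]
Suppose the mechanism makes at most $q$ calls. Consider its run on $x^{(i)}$ with the oracle for $\{x_j:j\ne i\}$. This run is independent of $x_i$, so it queries or outputs $x_i$ with probability at most $(q+1)/N$. If it does neither, the run with the oracle for $T$ is identical and does not output $x_i$. Summing over $i$ gives
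\[
\frac12\le m\left(\frac{e(q+1)}N+\delta\right),
\]
and hence $q+1\ge N/(4em)$.
\end{proof}

\end{document}
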